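\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\J}{\mathbf{J}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\tq}{\tilde q}
\newcommand{\tw}{\tilde\omega}
\newcommand{\tm}{\tilde m}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\Li}{Li}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\textbf{Zagier's modularity conjecture for highly twisted arborescent knots}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\renewcommand{\thefootnote}{}\footnotetext{\textbf{Keywords}: quantum modular forms, Kashaev invariant, arborescent knots, quantum dilogarithm, Sudler products. \textbf{Mathematics Subject Classification (2020)}: 57K16, 57K32, 11F37, 33D45.}}

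\begin{abstract}
Zagier's modularity conjecture predicts how the Kashaev invariant of a hyperbolic knot, viewed as a function on the rationals, transforms under $\mathrm{SL}(2,\mathbb Z)$. We prove the conjecture, including its arithmetic part, for every arborescent knot whose tree has a large weight or a large degree at each vertex. The threshold is universal, and the family contains knots of arbitrarily large volume and bridge number. Our transformation formula has an exponentially small error term whose dependence on the rational argument is explicit, so it remains effective far beyond the conjectured range of bounded denominators. We also show that the power series in the conjecture has a nonzero constant term at all but finitely many cusps modulo $1$.
\end{abstract}

\section{Introduction}

Let $J_{K,N}(q)$ be the $N$-th colored Jones polynomial of a knot $K$, normalized to be $1$ for the unknot, and let $\ee(x)=e^{2\pi ix}$. For a rational $x$ with denominator $N$, put $\J_K(x)=J_{K,N}(\ee(x))$. The number $\J_K(1/N)$ is the Kashaev invariant \cite{Ka,MM}. For hyperbolic $K$, the volume conjecture says that it grows at the exponential rate $\Vol(K)/(2\pi)$.

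Zagier \cite{Za} found that this growth should be one instance of a transformation law. Throughout the paper we write
\[
\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\mathrm{SL}(2,\mathbb Z),\quad c\ge1,\qquad \alpha=\frac ac,\qquad Y=cX+d,\qquad \hbar=\frac{2\pi ic}{Y}.
\]
Let $F_K$ be the invariant trace field of $K$, and $\cs(K)$ its Chern--Simons invariant. Following \cite[Conjecture 1]{BD}, the modularity conjecture asserts that there are a number $V_K\equiv\Vol(K)-i\cs(K)\pmod{i\pi^2}$ and formal power series $\Phi_\alpha(\hbar)=\sum_l\Phi_{\alpha,l}\hbar^l$ with the following two properties.\footnote{The sign of $\cs$ and the choice between $q$ and $q^{-1}$ are orientation conventions. As usual, they are understood to be matched.}
\begin{enumerate}
\item[(Z1)] For every $l_0$, as $X\to\infty$ along rationals with bounded denominators,
\[
\J_K(\gamma X)=(Y/c)^{3/2}e^{V_KY/(2\pi c)}\Big(\J_K(X)\sum_{l<l_0}\Phi_{\alpha,l}\hbar^l+O(|\hbar|^{l_0})\Big).
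\]
\item[(Z2)] We have $\Phi_\alpha\in C_\alpha\cdot F_K(\ee(\alpha))[[\hbar]]$, where a positive integer power of the constant $C_\alpha$ lies in $F_K(\ee(\alpha))$.
\end{enumerate}

Garoufalidis and Zagier \cite{GZ} treated the figure-eight knot $4_1$. Bettin and Drappeau \cite{BD} proved the conjecture for the hyperbolic knots with at most seven crossings other than $7_2$, and Wheeler \cite{Wh} obtained an analogue for one closed manifold. To our knowledge, the literature establishes the conjecture for only finitely many hyperbolic knots. In the special case of the volume conjecture, infinite families have been treated by Chen and Zhu \cite{CZ} (twist knots) and by J.~Murakami \cite{Mu} (double twist knots). See \cite{MWYY,WY} for related results on fillings of fundamental shadow links. For $4_1$, estimates valid for unbounded denominators were obtained in \cite{BD} and by Aistleitner and Borda \cite{AB}. They rely on the positivity of the terms of
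\begin{equation}\label{41}
\J_{4_1}(x)=\sum_{m\ge0}\big|(1-\ee(x))\cdots(1-\ee(mx))\big|^2 .
\end{equation}

In this paper we consider arborescent knots \cite{BS}. For tangles with four ends, write $T+T'$ for horizontal juxtaposition, $T^\perp$ for the rotation of $T$ by a right angle, and $Z_w$ for a horizontal row of $w\in\mathbb Z$ half twists. Take a rooted planar tree with $n\ge2$ vertices and integer weights $w_v$. To a vertex $v$ with children $v_1,\dots,v_k$ attach the tangle
\[
T_v=T_{v_1}^\perp+\dots+T_{v_k}^\perp+Z_{w_v}.
\]
Joining the right ends of the tangle at the root to its left ends gives the arborescent link of the tree. Let $k_v$ be the degree of $v$, and let $L_v=(k_v^2+w_v^2)^{1/2}$.

\begin{thm}\label{th1}
There is a universal constant $L_0$ such that every arborescent knot with $L_v\ge L_0$ at all vertices is hyperbolic and satisfies Zagier's modularity conjecture \textup{(Z1)}, \textup{(Z2)} for all $\gamma$.
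\end{thm}

We call these knots \emph{highly twisted}. There is no restriction on the size or shape of the tree, or on the signs and parities of the weights. For example, the theorem applies to all pretzel knots with at least $L_0$ columns, each having at least $L_0$ crossings. Their bridge number is the number of columns \cite{BZ}.

Property (Z1) follows from a stronger statement, in which the power series is replaced by a function and $X$ is an arbitrary large rational.

\begin{thm}\label{th2}
Let $K$ be highly twisted, and fix $\gamma$. There are constants $\eta,C>0$ and a function $\varphi_\alpha$ of a large real variable, with asymptotic expansion $\varphi_\alpha(Y)\sim\Phi_\alpha(\hbar)$, such that for all sufficiently large rationals $X$,
\[
\J_K(\gamma X)=(Y/c)^{3/2}e^{V_KY/(2\pi c)}\Big(\varphi_\alpha(Y)\J_K(X)+O\big(e^{-\eta Y}\J_{4_1}(X)^C\big)\Big).
\]
All constants depend only on $K$ and $\gamma$.
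\end{thm}

The conjecture as stated above does not say that $\Phi_\alpha$ is nonzero. Its constant term is a complex sum over residues modulo $c$, which might cancel. The next result shows that this can happen only finitely often.

\begin{thm}\label{th3}
Let $K$ be highly twisted. Then $\Phi_{\alpha,0}\ne0$ if $c=1$ or if $c$ is sufficiently large. Moreover, $\J_K$ has only finitely many zeros modulo $1$.
\end{thm}

Combining Theorem \ref{th2} with the bound for $\J_{4_1}$ from \cite{AB}, we can let the denominator of $X$ grow.

\begin{cor}\label{cor}
Let $K$ be highly twisted, fix $\gamma$, and let $A\to\infty$. Consider the rationals $X\in[A,A+1)$ with denominator $D$, where $\J_K(1/D)\neq0$. The formula
\[
\frac{\J_K(\gamma X)}{\J_K(X)}=(Y/c)^{3/2}e^{V_KY/(2\pi c)}\big(\varphi_\alpha(Y)+O(e^{-\eta Y/2})\big)
\]
holds for all such $X$ if $D\le A/(\log A)^3$. It holds for all but a proportion $o(1)$ of them if $D\le\exp(A^{0.49})$.
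\end{cor}

In particular, the analogue of the function $h$ studied in \cite{AB,Za} satisfies
\[
\log\left|\frac{\J_K(x)}{\J_K(1/x)}\right|=\frac{\Vol(K)}{2\pi x}-\frac32\log x+\log|\Phi_{0,0}|+O(x)
\]
at the corresponding points $x=1/X$.

Our method does not reach all hyperbolic knots. It needs the saddle point to lie close to the largest term of the state sum, and this is the purpose of the condition $L_v\ge L_0$. We have not computed $L_0$, and we do not know whether exceptional cusps in Theorem \ref{th3} actually occur.

The paper is organized as follows. Section \ref{s2} introduces the state sum and the quantum dilogarithm, and ends with an informal account of the proof. Section \ref{s3} contains the main estimate. Section \ref{s4} relates the saddle point to the hyperbolic structure. The results above are deduced in Section \ref{s5}.

\section{Racah sums and the quantum dilogarithm}\label{s2}

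We write $(z)_m=\prod_{l=0}^{m-1}(1-zq^l)$, and $(z;\tq)_m$ when the base is $\tq$. Let $\Lambda(x)=-\int_0^x\log|2\sin y|\,\mathrm dy$. This function is odd and $\pi$-periodic, and it extends holomorphically from $(0,\pi)$ to the strip $0<\Re x<\pi$. The Bernoulli polynomials are denoted by $B_l$.

The letters $v$ and $e$ stand for vertices and edges of the tree, and $I$ is the set of all $2n-1$ of them. A pair $v\in e$ is called an \emph{incidence}, and its two members are \emph{neighbors}. Unless they are called universal, constants may depend on $K$ and $\gamma$.

\subsection{The state sum}

Sums over the tree for invariants of arborescent knots are well known; see for example \cite{MMR}. We need the following form. Put $\theta_j(q)=(-1)^jq^{j(j+1)/2}$, and for $m\in\{0,\dots,N-1\}^I$ let
\[
F_N(m;q)=\prod_v\theta_{m_v}^{w_v}\prod_e\frac{q^{m_e}\prod_{v\in e}(q^{m_v+1})_{m_e}(q^{-m_v})_{m_e}}{(q)_{m_e}^2(q^{1+N})_{m_e}(q^{1-N})_{m_e}} .
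\]

\begin{lem}\label{statesum}
There is an integer $f\equiv n\pmod2$ such that for all $N\ge1$, as rational functions of $q$,
\[
J_{K,N}(q)=\frac{\theta_{N-1}^f\,q^{(N-1)(f+n)/2}}{(q^N-1)^n}\sum_mF_N(m;q)\prod_v(q^{m_v+1}-q^{-m_v}).
\]
\end{lem}

\begin{proof}
We use the recoupling theory of \cite{KL} with $q=A^4$ and all strands colored $N-1$. Let $[l]=(q^{l/2}-q^{-l/2})/(q^{1/2}-q^{-1/2})$. The unknot has the value $(-1)^{N-1}[N]$, and the framing factor is $\lambda=(-1)^{N-1}A^{N^2-1}$.

Under the operation $+$, the skein space of tangles is a commutative algebra with orthogonal idempotents $\pi_0,\dots,\pi_{N-1}$, where $\pi_j$ fuses the two strands to the color $2j$. The closure of $\pi_j$ is $[2j+1]$. The half twist $Z_1$ acts on $\pi_j$ by $\theta_j/\lambda$; this fixes its handedness. Rotation is given by a $6j$-symbol, which is a $q$-Racah polynomial \cite{KR}:
\[
\pi_j^\perp=\frac{(-1)^{N-1}[2j+1]}{[N]}\sum_{j'}\pi_{j'}\sum_{l=0}^{N-1}\frac{q^l(q^{j+1})_l(q^{-j})_l(q^{j'+1})_l(q^{-j'})_l}{(q)_l^2(q^{1+N})_l(q^{1-N})_l}.
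\]
(The inner sums are the orthogonal polynomials in $q^{j'+1}+q^{-j'}$ for the weight $[2j'+1]$ on $0\le j'<N$, normalized to be $1$ at $j'=0$.) Evaluating the tree from the leaves to the root, correcting the framing and dividing by the unknot, we obtain
\[
J_{K,N}=\lambda^{f_0}\sum_mF_N(m;q)\prod_v\frac{(-1)^{N-1}[2m_v+1]}{[N]}
\]
with an integer $f_0$ independent of $N$. Since $J_{K,2}$ is a nonzero Laurent polynomial in $A^4$, we have $3f_0+2n\equiv0\pmod4$. Thus $f_0=2f$ with $f\equiv n\pmod 2$, and the claim follows by collecting signs and powers of $q$.
\end{proof}

\subsection{The quantum dilogarithm}

In this subsection $Y$ is a complex number with $\Re Y>0$, and
\[
q=\ee(\gamma X)=\ee\Big(\frac ac-\frac1{cY}\Big),\qquad\tq=\ee(X)=\ee\Big(\frac{Y-d}c\Big).
\]
Let $G(t)$ be Faddeev's quantum dilogarithm with parameter $\mathsf b=Y^{-1/2}$, evaluated at $-i\mathsf b(t-\frac{1+Y}2)$. We recall its standard properties \cite{Fa,AK}. It is meromorphic, with poles at $-l-l'Y$ and zeros at $1+Y+l+l'Y$ for integers $l,l'\ge0$. It satisfies
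\begin{gather}
G(t+1)=(1-\ee(-t/Y))G(t),\qquad G(t+Y)=(1-\ee(-t))G(t),\label{Gshift}\\
G(t)G(1+Y-t)=\exp\Big(\frac{\pi i}{12}\Big(Y+\frac1Y\Big)-\frac{\pi i}Y\Big(t-\frac{1+Y}2\Big)^2\Big).\label{Ginv}
\end{gather}
As $Y\to\infty$ with $\Im Y$ and $\beta$ bounded, we have
\begin{equation}\label{Gas}
\log G(Yp+\beta)\sim-\sum_{l\ge0}\frac{B_l(\beta)}{l!}\Big(\frac{-2\pi i}Y\Big)^{l-1}\Li_{2-l}(\ee(-p))
\end{equation}
locally uniformly in $0<\Re p<1$, with branches continued from $\Im p<0$.

On the group $\mathbb G=(\mathbb Z/c\mathbb Z)\times\mathbb C$ consider two elements and two characters:
\[
\sigma=(a,1),\qquad\tau=(1,Y),\qquad\omega(r,t)=\ee\Big(\frac rc-\frac t{cY}\Big),\qquad\tw(r,t)=\ee\Big(\frac{dr-t}c\Big).
\]
For integers $m,\tm$ we have $\omega(m\sigma-\tm\tau)=q^m$ and $\tw(m\sigma-\tm\tau)=\tq^{\tm}$. The kernel of $\tw$ is $\mathbb Z\sigma$. Define
\[
E(r,t)=\prod_{\substack{0\le j,j'<c\\ r+aj+j'\equiv0\ (c)}}G\Big(\frac{t+j+j'Y}c\Big).
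\]
Up to normalization, this is the modular quantum dilogarithm of \cite{Di,SS}. It has no poles in $\Re t>0$ and no zeros in $\Re t<1+\Re Y$. Under a shift by $\sigma$ or $\tau$ the product telescopes, and \eqref{Gshift} gives
\begin{equation}\label{Eshift}
E(\xi+\sigma)=(1-\omega(\xi))E(\xi),\qquad E(\xi+\tau)=(1-\tw(\xi))E(\xi).
\end{equation}
Letting $\xi\to0$ shows that $E(\tau)=YE(\sigma)$. With $\Pi(\xi,\mu)=E(\xi+\mu)/E(\xi)$, iteration of \eqref{Eshift} gives
\begin{equation}\label{recip}
(\omega(\xi))_m=(\tq\,\tw(\xi);\tq)_{\tm}\ \Pi(\xi,m\sigma-\tm\tau)\qquad(m,\tm\ge0).
\end{equation}
This is a form of the reciprocity law for the $q$-Pochhammer symbol on which \cite{BD} is based.

Pairing the index $(j,j')$ with $(c-1-j,c-1-j')$ and using \eqref{Ginv}, we find that for $\xi=(r,t)$,
\begin{equation}\label{gauss}
g(\xi):=\frac{E(\sigma+\xi)E(\tau-\xi)}{E(\sigma)E(\tau)}=\varepsilon(r)\exp\Big(-\frac{\pi i\,t(t+1-Y)}{cY}\Big),\qquad\varepsilon(r)^{4c^2}=1 .
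\end{equation}
By \eqref{Eshift}, we have $g(m\sigma-\tm\tau)=\theta_m(q)/\theta_{\tm}(\tq)$. Finally, \eqref{Gas} and the distribution relation of the dilogarithm give
\begin{equation}\label{Eas}
\log E(r,Yp+\beta)=-\frac Y{\pi c}\Big(\Lambda(\pi p)+\frac{i\pi^2}2B_2(p)\Big)+O(1)
\end{equation}
locally uniformly in $0<\Re p<1$.

From now on $Y_0$ is a large real number, and
\begin{equation}\label{standing}
N\ge Y_0,\qquad|Y-Y_0|\le N^{-4},\qquad\kappa=(0,\nu)\in\mathbb G,\quad|\nu|\le N^{-3}.
\end{equation}
We also need a rough estimate near the edges of the strip and beyond.

\begin{lem}\label{crude}
Assume that $\Im t=O(1)$ and $\Re t=O(Y_0)$. The quantity
\[
\log|E(r,t)|+\frac{Y_0}{\pi c}\Lambda\Big(\frac{\pi\Re t}{Y_0}\Big)
\]
is at most $O(\log N)$ if $\Re t\ge1/(4N)$. It is at least $-O(\log N)$ if $\Re(1+Y-t)\ge1/(4N)$.
\end{lem}

\begin{proof}
We have $\sum_{j'=0}^{c-1}\Lambda((x+\pi j')/c)=\Lambda(x)/c$, and a change of $O(1/Y_0)$ in the argument changes $Y_0\Lambda$ by $O(\log Y_0)$. It is therefore enough to prove the corresponding bounds for $G$. By \eqref{Ginv} we need only the upper bound, for $\Re t\gg1/N$.

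The second relation in \eqref{Gshift} reduces this to the case $\Re t\le Y_0+1/2$. We then use the first relation to move $t$ to $Y_0/2+O(1)$, where $|G|\asymp1$. The factors that occur are $1-\ee(-t'/Y)$ with $t'\in t+\mathbb Z$ and $1/N\ll\Re t'\le Y_0-1/2$. The boundedly many factors closest to $0$ or $Y_0$ contribute $O(\log N)$ to the logarithm. For the others, the logarithm of the modulus is
\[
\log\big(2\sin(\pi\Re t'/Y_0)\big)+O\big(1/\min(\Re t',Y_0-\Re t')\big).
\]
Comparing the sum of these terms with an integral finishes the proof.
\end{proof}

\subsection{Factoring the summand}

For $\xi,\mu\in\mathbb G$ let
\[
\B(\xi,\mu)=\frac{\Pi(\sigma+\xi,\mu)\Pi(\tau-\xi,\mu)}{\Pi(\sigma,\mu)^2}=\frac{E(\sigma+\xi+\mu)E(\tau-\xi+\mu)}{Yg(\xi)E(\sigma+\mu)^2}.
\]
For $\xi\in\mathbb G^I$ define
\[
\begin{split}
\F_\kappa(\xi)={}&\prod_v\big(\omega(\sigma+\xi_v)-\omega(\tau-\xi_v)\big)g(\xi_v)^{w_v}\ \prod_{v\in e}\B(\xi_v,\xi_e)\\
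&\times\prod_e\frac{\omega(\xi_e)}{\tw(\xi_e)}\cdot\frac{\Pi(\sigma,\xi_e)^2}{\Pi(\sigma+\kappa,\xi_e)\Pi(\sigma-\kappa,\xi_e)} .
\end{split}
\]
The reflection $\rho(\xi)=\tau-\sigma-\xi$ exchanges $\sigma+\xi$ and $\tau-\xi$. Hence
\begin{equation}\label{odd}
\F_\kappa\text{ changes sign when any one }\xi_v\text{ is replaced by }\rho(\xi_v).
\end{equation}

A \emph{cell} is a set $\mathcal C=\prod_{i\in I}\mathcal C_i$, where $\mathcal C_i$ consists of all points $(r,t)$ of a given coset of $\mathbb Z\sigma$ with
\[
-\frac1{4N}\le\Re t\le Y_0-\frac3{4N}.
\]
We require that $|\Im t|\le C_0$ on each coset, and allow constants to depend on $C_0$. We denote the constant value of $\tw$ on $\mathcal C_i$ by $y_i$.

Now let $X_0$ be a large rational with denominator $D$, and let $Y_0=cX_0+d$. The denominator of $\gamma X_0$ is $N=DY_0$, and $aN\equiv D\pmod c$. For $|Y-Y_0|\le N^{-4}$, the element
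\begin{equation}\label{kappa}
\kappa=N\sigma-D\tau=(0,N-DY)
\end{equation}
therefore satisfies \eqref{standing}.

\begin{prop}\label{factor}
Let $\tm\in\{0,\dots,D-1\}^I$. The points $m\sigma-\tm\tau$ with $\lfloor m_i/Y_0\rfloor=\tm_i$ for all $i$ form a cell, with $y_i=\tq^{\tm_i}$. On this cell,
\[
F_N(m;q)\prod_v(q^{m_v+1}-q^{-m_v})=F_D(\tm;\tq)\,\F_\kappa(m\sigma-\tm\tau).
\]
\end{prop}

\begin{proof}
The first claim holds because $m_i-\tm_iY_0\in D^{-1}\mathbb Z$ and $D\le N$. Put $\xi=m\sigma-\tm\tau$. Apply \eqref{recip} with the lengths $m_e,\tm_e$ at the points $\sigma+\xi_v$, $\tau-\xi_v$, $\sigma$ and $\sigma\pm\kappa$. At these points the pair $(\omega,\tq\tw)$ equals
\[
(q^{m_v+1},\tq^{\tm_v+1}),\qquad(q^{-m_v},\tq^{-\tm_v}),\qquad(q,\tq),\qquad(q^{1\pm N},\tq^{1\pm D}),
\]
respectively. On a cell all values of $E$ involved are finite, and those in denominators are nonzero. The remaining factors are matched by $g(\xi_v)=\theta_{m_v}(q)/\theta_{\tm_v}(\tq)$ and $\omega(\xi_e)/\tw(\xi_e)=q^{m_e}/\tq^{\tm_e}$.
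\end{proof}

\subsection{The heuristic picture}

Proposition \ref{factor} divides the sum for $\J_K(\gamma X)$ into cells, one for each term of the sum for $\J_K(X)$. For $4_1$, the terms in a cell are positive and peak at $5/6$ of its length \cite{AB,BD}. Here they peak where every vertex variable is at $1/2$ and every edge variable is at $1/4$ of the length. The height of this peak corresponds to $2n-2$ regular ideal octahedra, so it is exponentially too large.

We expand the cell sum in harmonics $\tw(\xi_v)^l$. By \eqref{odd}, the harmonic $l=0$ vanishes identically. This is an exact version of the ``big cancellation'' observed for twist knots in \cite{CZ}. The harmonics $l=\pm1$ have the right size. They combine to produce the factor $\tq^{\tm_v+1}-\tq^{-\tm_v}$, which is precisely the part of the summand for $\J_K(X)$ that is missing from $F_D$.

To see their size, we move the contours a distance $O(1/L_0)$ into the complex domain, in the spirit of Ohtsuki's method \cite{Oh}. This cannot be done next to a variable which is far from the peak. However, each such variable lowers the exponent by a universal amount for each of its neighbors, while leaving a neighbor unmoved costs only $O(1/L_0)$. This is why $L_0$ does not depend on the tree.

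\section{The sum over a cell}\label{s3}

We describe a point $\xi_i=(r_i,t_i)$ by the coordinates $p_i$ and $x_i$, where
\[
t_i=Y_0p_i,\qquad p_v=\frac12+\frac{x_v}\pi,\qquad p_e=\frac14+\frac{x_e}\pi .
\]

\subsection{The potential}

Define
\begin{align*}
H(u,x)&=2\Lambda(\pi/4+x)+\Lambda(\pi/4-x+u)+\Lambda(\pi/4-x-u),\\
P(x)&=\sum_{v\in e}H(x_v,x_e)-i\sum_v(w_vx_v^2+2\pi x_v).
\end{align*}
For small complex $x_v,x_e$, formulas \eqref{gauss} and \eqref{Eas} give
\begin{equation}\label{local}
\begin{split}
\log\B(\xi_v,\xi_e)&=\frac{Y_0}{\pi c}\big(H(x_v,x_e)-i\pi^2p_e\big)+O(\log N),\\
\log g(\xi_v)&=\frac{iY_0}{\pi c}\Big(\frac{\pi^2}4-x_v^2\Big)+O(1),\qquad\log\tw(\xi_i)=-\frac{Y_0}{\pi c}\,2i\pi^2p_i+O(1).
\end{split}
\end{equation}
The two terms $-i\pi^2p_e$ belonging to an edge cancel against $1/\tw(\xi_e)$. Thus the exponential part of $\F_\kappa\prod_v\tw(\xi_v)$ is
\begin{equation}\label{exppart}
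\exp\Big(\frac{Y_0}{\pi c}\Big(P(x)+i\pi^2\sum_v\Big(\frac{w_v}4-1\Big)\Big)\Big).
\end{equation}
At an arbitrary point of a cell, $g$, $\omega$ and $\tw$ have modulus $\asymp1$, and Lemma \ref{crude} gives
\begin{equation}\label{global}
\log|\B(\xi_v,\xi_e)|\le\frac{Y_0}{\pi c}H(\Re x_v,\Re x_e)+O(\log N).
\end{equation}
In both situations the quotient involving $\kappa$ in $\F_\kappa$ is at most $N^{O(1)}$, by Lemma \ref{crude} and \eqref{Eas}.

\begin{lem}\label{Hlemma}
Every sufficiently small universal $\delta>0$ has the following properties.
\begin{enumerate}
\item[(i)] Let $(u,x)\in\mathbb R^2$, and obtain $(u',x')$ by replacing one or both coordinates by $0$. Assume that each replaced coordinate has distance at least $0.9\delta$ from $\pi\mathbb Z$, and that a retained coordinate has modulus at most $1.1\delta$. Then $H(u,x)\le H(u',x')-\delta^2/2$.
\item[(ii)] If $z,z+\Delta\in\mathbb C^2$ have coordinates of modulus at most $2\delta$, then
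\[
\Re\big(H(z+\Delta)-H(z)-\mathrm dH(z)\Delta\big)\le-\tfrac12|\Re\Delta|^2+3|\Im\Delta|^2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $s=\pi/4-x\in(-\pi/2,\pi/2]$. The function $H$ is even in $u$. For $0<u<\pi/2$, the derivative $\partial_uH=\log|\sin(s-u)/\sin(s+u)|$ has the sign of $-\sin2s$.

If $s\le0$ or $s=\pi/2$, it follows that $H\le H(\pi/2,x)=0$. If $0<s<\pi/2$, then $H\le2\Lambda(\pi/2-s)+2\Lambda(s)$, with equality only for $u\equiv0$. The last expression has derivative $2\log\cot s$. Hence the origin is the only global maximum of $H$ on $(\mathbb R/\pi\mathbb Z)^2$. Near the origin,
\[
H(u,x)=4\Lambda(\pi/4)-u^2-2x^2+O(|u|^3+|x|^3).
\]
Claim (i) follows from this expansion in a fixed neighborhood of the origin, and from compactness outside it. Claim (ii) follows from Taylor's formula, since the Hessian is close to $\operatorname{diag}(-2,-4)$.
\end{proof}

We fix such a $\delta$, and take $L_0$ sufficiently large in terms of $\delta$.

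For small complex $u,u'$, the function $x\mapsto H(u,x)+H(u',x)$ has a unique small critical point $x=O(|u|^2+|u'|^2)$. In terms of $s=\pi/4-x$, it satisfies $\cos^4s=(\cos^2u-\cos^2s)(\cos^2u'-\cos^2s)$, that is,
\begin{equation}\label{sec}
\sec^2s=\sec^2u+\sec^2u'.
\end{equation}
Let $W(u,u')$ be the critical value. Then $\partial_uW=-\ell(u,u')$, where
\begin{equation}\label{ell}
\ell(u,u')=\log\frac{\sin(s+u)}{\sin(s-u)},\qquad\sinh\frac{\ell(u,u')}2=\tan u\cos u'.
\end{equation}
The second formula follows from the first and \eqref{sec}.

\begin{lem}\label{saddle}
The function $P$ has a critical point $x^*$ with
\[
|x_v^*|\le\frac4{L_v},\qquad\frac{3k_v}{L_v^2}\le-\Im x_v^*\le\frac{4k_v}{L_v^2},\qquad|x_e^*|\le\frac1{L_0}.
\]
Let $x=x^*+\Delta$ satisfy $|x_i|\le2\delta$ for all $i$, and $|\Im\Delta_v|\le2|\Im x_v^*|$ for all $v$. Then
\begin{equation}\label{star}
\Re\big(P(x)-P(x^*)\big)\le-\frac14\sum_i(\Re\Delta_i)^2+\frac{500}{L_0}\#\{v:\Im\Delta_v\ne0\}+6\sum_e(\Im\Delta_e)^2 .
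\end{equation}
\end{lem}

\begin{proof}
After eliminating the edge variables, the critical point equations read
\[
x_v=\frac{-\pi i}{\beta_v+iw_v},\qquad\beta_v=\sum_{v'\text{ adjacent to }v}\frac{\ell(x_v,x_{v'})}{2x_v}.
\]
On the polydisc $|x_v|\le4/L_v$ we have $\beta_v=k_v(1+O(L_0^{-2}))$ with a universal constant. The right hand sides thus map this polydisc into itself, and Brouwer's theorem gives a solution. The bounds for $x^*$ can be read off from the equations.

By Lemma \ref{Hlemma}(ii), the left hand side of \eqref{star} is at most
\[
\sum_ik_i\Big(-\frac12(\Re\Delta_i)^2+3(\Im\Delta_i)^2\Big)+2\sum_vw_v\Re\Delta_v\Im\Delta_v,
\]
where $k_e=2$. We have $2|w_v\Re\Delta_v\Im\Delta_v|\le k_v(\Re\Delta_v)^2/4+4w_v^2(\Im\Delta_v)^2/k_v$. Since $|\Im\Delta_v|\le8k_v/L_v^2$, we also have $(3k_v+4w_v^2/k_v)(\Im\Delta_v)^2\le448/L_v$. This proves \eqref{star}.
\end{proof}

\subsection{Summation over a window}

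Fix a cell. For each $i$ choose endpoints $t_i^\pm$ with $\Im t_i^\pm=\frac12\Im Y$, whose coordinates are $x_i=\pm\delta+O(1/Y_0)$. We can arrange that $\Re t_i^\pm$ has distance at least $1/10$ from the real parts of all points of the coset, and that $t_v^-+t_v^+=Y-1$ for each vertex. The points of $\mathcal C_i$ with $\Re t_i^-<\Re t<\Re t_i^+$ form the \emph{window} $\mathcal W_i$.

Let $\Gamma_i^-$ and $\Gamma_i^+$ be paths from $t_i^-$ to $t_i^+$, each made of a vertical, a horizontal and another vertical segment. For an edge, the horizontal part of $\Gamma_e^\pm$ lies at $\Im x=\pm1/L_0$, and we use a third such path $\Gamma_e^0$ at height $\Im x_e^*$. For a vertex, the horizontal part of $\Gamma_v^-$ lies at height $\Im x_v^*<0$, and $\Gamma_v^+$ is the image of $\Gamma_v^-$ under $t\mapsto Y-1-t$, traversed backwards. We write $\int\mathrm d\xi=c^{-1}\sum_r\int\mathrm dt$.

\begin{lem}\label{summation}
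Let $h$ be holomorphic, for every $r$, on the closed rectangle bounded by $\Gamma_i^-$ and $\Gamma_i^+$. Put $\chi=\tw/y_i$. If $i=e$ is an edge, then
\[
\sum_{\mathcal W_e}h=\int_{\Gamma_e^0}h\,\mathrm d\xi+\int_{\Gamma_e^-}\frac{h\chi}{1-\chi}\,\mathrm d\xi+\int_{\Gamma_e^+}\frac{h\chi^{-1}}{1-\chi^{-1}}\,\mathrm d\xi .
\]
If $i=v$ is a vertex and $h\circ\rho=-h$, then with $\chi'=\tq y_v\tw$,
\[
\sum_{\mathcal W_v}h=(y_v^{-1}-\tq y_v)\int_{\Gamma_v^-}\frac{h\,\tw}{(1-\chi)(1-\chi')}\,\mathrm d\xi .
\]
All denominators are $\gg1$ on the respective paths.
\end{lem}

\begin{proof}
The poles of $1/(1-\chi)$ are the points of the coset, and the residue at each of them is $c/(2\pi i)$. The sum is therefore the integral of $h/(1-\chi)$ over $\Gamma_i^--\Gamma_i^+$. Rearranging gives the first formula, for vertices as well as edges, with the first integral taken along any path between the endpoints.

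For a vertex, the substitution $\xi\mapsto\rho(\xi)$ gives $\int_{\Gamma_v^+}h=-\int_{\Gamma_v^-}h$. These two integrals are also equal by Cauchy's theorem, so they vanish. Since $\chi^{-1}\circ\rho=\chi'$, the same substitution combines the other two terms into the integral of $h\big(\chi/(1-\chi)-\chi'/(1-\chi')\big)$ over $\Gamma_v^-$. This is the second formula. The last claim follows from the choice of the endpoints.
\end{proof}

\subsection{The main estimate}

Let $\Gamma$ be the product of the segments $|\Re x_i|\le\delta$, $\Im x_i=\Im x_i^*$, and put
\[
\Psi_\kappa(Y)=\int_\Gamma\F_\kappa(\xi)\prod_v\tw(\xi_v)\,\mathrm d\xi .
\]
This integral does not depend on the cell.

\begin{prop}\label{cell}
There are $\eta,C>0$ such that under \eqref{standing}, every cell $\mathcal C$ satisfies
\[
\sum_{\xi\in\mathcal C}\F_\kappa(\xi)=\Psi_\kappa(Y)\prod_v(y_v^{-1}-\tq y_v)+O\Big(N^C\exp\Big(\frac{Y_0}{\pi c}\Re P(x^*)-\eta Y_0\Big)\Big).
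\]
\end{prop}

\begin{proof}
We sort the points of the cell according to the set $S=\{i:\xi_i\notin\mathcal W_i\}$. Let $S'$ consist of $S$ and all neighbors of its elements, and let $s$ be the number of incidences which meet $S$. Then $\#S'\le2s$. We freeze the variables in $S'$, which can be done in $N^{O(1)}$ ways.

Each remaining variable runs through its window, and so do all of its unfrozen neighbors; its frozen neighbors lie in their windows too. Hence $\F_\kappa$ is holomorphic in the remaining variables on the product of their rectangles. In view of \eqref{odd}, we can apply Lemma \ref{summation} to each of them.

Note that $|\chi|$, $|\chi'|$ and $|\tw|$ are all $\asymp\exp(\frac{Y_0}{\pi c}\cdot2\pi\Im x)$. For each unfrozen variable we split the resulting expression into pieces. The \emph{main piece} is the integral over the corresponding factor of $\Gamma$, with kernel $1$ for an edge and $(y_v^{-1}-\tq y_v)\tw$ for a vertex. The other pieces are of three types.
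\begin{enumerate}
\item[(a)] Integrals over segments on which $|\Re x_i|=\delta+O(1/Y_0)$. The kernel is $O(1)$ for an edge and $O(|\tw|)$ for a vertex.
\item[(b)] For a vertex, the integral over the horizontal segment with the remainder of the kernel, which is $O(|\tw|^2)$.
\item[(c)] For an edge, the integrals at height $\pm1/L_0$. The kernel is $O(\exp(-\frac{Y_0}{\pi c}\cdot\frac{2\pi}{L_0}))$.
\end{enumerate}

Choose one piece for each unfrozen variable, and a point of the resulting domain of integration. Let $x$ be its coordinate vector, with the coordinates in $S$ replaced by $0$. At the $s$ incidences meeting $S$ both variables are frozen, and we use \eqref{global} and Lemma \ref{Hlemma}(i). At all other incidences we use \eqref{local}. The term $i\pi^2p_e$ cancels for an unfrozen edge, and changes the modulus by a bounded factor for a frozen one. Since $|\tw|\asymp1$ at frozen variables, we obtain
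\[
\Big|\F_\kappa\prod_{v\notin S'}\tw(\xi_v)\Big|\le N^{O(1)}\exp\Big(\frac{Y_0}{\pi c}\Big(\Re P(x)-\frac{s\delta^2}2\Big)\Big).
\]
We now apply \eqref{star}, and list the contributions to the exponent relative to $\Re P(x^*)$, in units of $Y_0/(\pi c)$.
\begin{itemize}
\item The frozen variables together contribute at most $s(1000/L_0-\delta^2/2)$.
\item A main piece contributes at most $0$.
\item A piece of type (a) contributes at most $500/L_0-\delta^2/16$.
\item A piece of type (b) contributes at most $2\pi\Im x_v^*$.
\item A piece of type (c) contributes at most $24/L_0^2-2\pi/L_0$.
\end{itemize}
If $L_0$ exceeds a universal constant, the total is negative unless $S$ is empty and all pieces are main pieces. That single case gives the main term.
\end{proof}

\section{The geometry of the saddle point}\label{s4}

With $f$ as in Lemma \ref{statesum}, and with $p^*$ corresponding to $x^*$, define
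\[
V_K=2P(x^*)+i\pi^2\Big(\frac12\sum_vw_v+2f\Big),\qquad z_i=\ee(-p_i^*).
\]
By Lemma \ref{saddle},
\begin{equation}\label{nondeg}
z_v^2\ne1,\qquad z_e\ne1,\qquad z_ez_v^{\pm1}\ne1 .
\end{equation}

\begin{prop}\label{geometry}
The knot $K$ is hyperbolic, and $V_K\equiv\Vol(K)-i\cs(K)\pmod{i\pi^2}$. The numbers $z_v+z_v^{-1}$ and $z_e$ belong to $F_K$.
\end{prop}

\begin{proof}
We follow the approach of Wong and Yang \cite{WY}, keeping track of the uniformity in the tree.

\emph{The augmented link.} For each $v$ let $C_v$ be a circle around the two strands of $Z_{w_v}$, with longitude $\lambda_v$ and meridian $\mu_v$. Let $M$ be the complement of $K\cup\bigcup_vC_v$. Filling along the $\mu_v$ gives back $S^3\setminus K$.

The circle $C_v$ bounds $k_v$ twice-punctured discs, one between each two consecutive branches at $v$. These discs cut $M$ into \emph{blocks}, one for each edge. A block is the double of a truncated tetrahedron along its hexagonal faces, with the six edges removed. Two opposite edges belong to the circles $C_v,C_{v'}$, and the other four belong to $K$. Thus $M$ is a fundamental shadow link complement \cite{CT}; see also \cite{IMP}. In its complete structure every block consists of two regular ideal octahedra.

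When all weights vanish, $M$ is a double, and each half twist is a regluing along a thrice-punctured sphere. By \cite[Section 2.4]{WY}, the Chern--Simons invariant of such a double is $0$ modulo $\pi^2$, and each half twist changes it by $\pi^2/2$. The complex volume of $M$ is therefore
\[
V_M\equiv2(n-1)W(0,0)+\frac{i\pi^2}2\sum_vw_v\pmod{i\pi^2}.
\]

\emph{Deformations.} Write $\hol$ for logarithmic holonomy. If $n=2$ and both weights vanish, then $M$ is the complement of the Borromean rings. By Thurston's deformation theory \cite{Th,NZ}, there is a universal bidisc of parameters $(u,u')$ for which its two octahedra, each divided into four positively oriented tetrahedra, define a structure with $\hol\lambda=4iu$, $\hol\lambda'=4iu'$ and a complete third cusp.

Cut this structure open to get a deformed block. Each boundary component consists of two ideal triangles. Its three complex dihedral angles are determined by the holonomies around its three punctures. They thus depend only on $u$, respectively $u'$, and are symmetric in the two punctures on $K$. Blocks with matching parameters can consequently be glued, with or without half twists.

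For any tree we obtain in this way a holomorphic family of structures on $M$ with positively oriented tetrahedra. It is defined on a polydisc of universal radius, it satisfies $\hol\lambda_v=4iu_v$, and the cusp of $K$ is complete. We claim that
\begin{equation}\label{hol}
\hol\mu_v=-\sum_{v'\text{ adjacent to }v}\ell(u_v,u_{v'})-2iw_vu_v .
\end{equation}
The sign of the last term fixes our orientation convention.

It suffices to check \eqref{hol} for small positive $u_v$. The holonomy is then that of the cone manifold assembled from doubles of truncated tetrahedra with opposite dihedral angles $2u,2u'$ and four angles equal to zero. So $\hol\mu_v$ is minus the length of the singular circle, plus the twist $-\frac12w_v\hol\lambda_v$. The Gram matrix of the tetrahedron has the off-diagonal entries $-\cos2u$, $-\cos2u'$, and $-1$ elsewhere. Its cofactors show that the edge with angle $2u$ has length $\ell$ given by
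\[
\cosh\ell=\frac{2+(1-\cos2u)\cos2u'}{1+\cos2u}=1+2\tan^2u\cos^2u'.
\]
This agrees with \eqref{ell}, and proves \eqref{hol}.

\emph{Dehn filling.} The equations $\partial P/\partial x_v=0$ say exactly that $\hol\mu_v=2\pi i$ at $u_v=x_v^*$. For large $L_0$ this point lies in our polydisc. The completion of the corresponding structure is therefore the complete hyperbolic structure of $S^3\setminus K$. By the formula of Neumann--Zagier and Yoshida \cite{NZ,Yo,Ne}, its complex volume is congruent modulo $i\pi^2$ to
\[
V_M+\frac1{2i}\int\sum_v\hol\mu_v\ \mathrm d\hol\lambda_v-\pi\sum_v\hol\lambda_v,
\]
where the integral starts at the complete structure. By \eqref{hol} and $\partial_uW=-\ell$, this is congruent to $2P(x^*)+\frac{i\pi^2}2\sum_vw_v$, and hence to $V_K$.

\emph{Traces.} Lift the holonomy of $K$ to $\mathrm{SL}(2,\mathbb C)$ so that meridians have trace $2$. Since $K$ is a knot, all traces lie in $F_K$ \cite{NR}. Let $e=vv'$, $u=x_v^*$ and $u'=x_{v'}^*$. On the four-punctured sphere belonging to $e$, the curves $\lambda_v$ and $\lambda_{v'}$ have the traces
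\[
T_1=-2\cos2u=z_v+z_v^{-1},\qquad T_2=-2\cos2u'.
\]
The third trace coordinate $T_3$ of this sphere satisfies the Fricke relation
\[
T_1^2+T_2^2+T_3^2+T_1T_2T_3=8(T_1+T_2+T_3)-28 .
\]
By \eqref{sec}, the discriminant of this quadratic equation for $T_3$ is $-(16\cos^2u\cos^2u'\tan s)^2$. Hence $i\tan s\in F_K$, and so $z_e=-e^{2is}\in F_K$.
\end{proof}

\section{Zagier's conjecture}\label{s5}

\subsection{The transformation formula}

We first record a bound for Sudler products. Let $X_0$ have denominator $D$, and let $\Pi_m=\prod_{l=1}^m|1-\ee(lX_0)|$ for $0\le m<D$. By \eqref{41} and the identity $\Pi_m\Pi_{D-1-m}=D$, the numbers $D$, $\Pi_m$ and $1/\Pi_m$ are all at most $\J_{4_1}(X_0)^{1/2}$. If $|\tq-\ee(X_0)|\le(2D)^{-4}$, then each factor $1-\tq^l$ with $|l|<2D$ and $D\nmid l$ differs from $1-\ee(lX_0)$ by a relative error of at most $1/(4D^2)$. Consequently,
\begin{equation}\label{sudler}
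\sum_{\tm}|F_D(\tm;\tq)|\ll\J_{4_1}(X_0)^C .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $X_0$ be the given rational, and let $D,Y_0,N,\kappa$ be as in \eqref{kappa}. We let $Y$ vary in the disc $|Y-Y_0|\le N^{-4}$. Since $q^N=\ee(-\nu/(cY))$ and $\tq^D=\ee(-\nu/c)$, the function
\[
\Theta(Y)=\Big(\frac{\theta_{N-1}(q)}{\theta_{D-1}(\tq)}\Big)^f\Big(\frac{q^{N-1}}{\tq^{D-1}}\Big)^{(f+n)/2}\Big(-\frac{\tq^D-1}{q^N-1}\Big)^n
\]
is holomorphic there. On the boundary circle, $|q^N-1|\gg N^{-5}$.

On this circle, split the sum in Lemma \ref{statesum} according to Proposition \ref{factor}, and apply Proposition \ref{cell} to each cell. We have $y_v^{-1}-\tq y_v=-(\tq^{\tm_v+1}-\tq^{-\tm_v})$. The main terms therefore add up to the state sum of Lemma \ref{statesum} for $J_{K,D}(\tq)$. Using \eqref{sudler} for the error terms, we obtain
\[
J_{K,N}(q)-\Theta(Y)\Psi_\kappa(Y)J_{K,D}(\tq)\ll N^C\J_{4_1}(X_0)^C\exp\Big(\frac{Y_0\Re V_K}{2\pi c}-\eta Y_0\Big).
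\]
The left hand side is holomorphic in the disc. By the maximum principle, the same bound holds at $Y=Y_0$.

At this point $\kappa=0$ and $\theta_{N-1}(q)=\theta_{D-1}(\tq)=1$, so $\Theta=(-Y)^n(\tq/q)^{(f+n)/2}$. Also $N\le Y_0\J_{4_1}(X_0)^{1/2}$. After adjusting $\eta$ and $C$, we get the formula of the theorem with
\[
\varphi_\alpha(Y)=(Y/c)^{-3/2}e^{-V_KY/(2\pi c)}(-Y)^n(\tq/q)^{(f+n)/2}\Psi_0(Y).
\]
This function is defined for all large real $Y=Y_0$, and depends on $\gamma$ only through $\alpha$.

It remains to expand $\varphi_\alpha$. On the component $r\in(\mathbb Z/c\mathbb Z)^I$, formulas \eqref{Gas} and \eqref{gauss} show that the integrand of $\Psi_0$ is the exponential \eqref{exppart} times a holomorphic amplitude with an asymptotic expansion
\begin{equation}\label{amplitude}
Y^{-2(n-1)}A_r(x)\Big(1+\sum_{l\ge1}a_{r,l}(x)\hbar^l\Big)
\end{equation}
near $x^*$. Here $A_r(x^*)\neq0$ by \eqref{nondeg}. On $\Gamma$, estimate \eqref{star} gives $\Re(P(x)-P(x^*))\le-|x-x^*|^2/4$, so Laplace's method applies. Each of the $2n-1$ integrations contributes a factor $Y^{1/2}$. Together with $\Theta$, the total power of $Y$ is
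\[
n-2(n-1)+\frac{2n-1}2=\frac32 .
\]
The exponential factors in \eqref{exppart} and in $\tq^{(f+n)/2}$ combine to $e^{V_KY/(2\pi c)}$. Hence $\varphi_\alpha$ has an asymptotic expansion $\Phi_\alpha\in\mathbb C[[\hbar]]$.
\end{proof}

\subsection{Arithmeticity}

\begin{proof}[Proof of Theorem \ref{th1}]
Hyperbolicity and (Z1) follow from Proposition \ref{geometry} and Theorem \ref{th2}. To prove (Z2), we examine the expansion just obtained. Put $\zeta=\ee(\alpha)$ and $\omega_i=\omega(\xi_i)=\ee((r_i-p_i)/c)$. Let $\omega^{(r)}$ be the value of the vector $\omega=(\omega_i)$ at $x^*$ on the component $r$. It runs through all $c$-th roots of $z=(z_i)$.

We apply \eqref{Gas} to the factors of $E$. The parameters $\beta$ lie in $c^{-1}\mathbb Z$, and the arguments of the polylogarithms have the form $\zeta^j\omega_e$ or $\zeta^j\omega_e\omega_v^{\pm1}$. Also $q=\zeta e^{-\hbar/c^2}$. It follows that $A_r^{8c^2}$ and the $a_{r,l}$ in \eqref{amplitude} are rational functions of $\omega$ over $\mathbb Q(\zeta)$, and that these rational functions do not depend on $r$.

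The phase is $2iP/\hbar$ up to a constant. Its second derivatives with respect to the variables $\log\omega_i$ are $\hbar^{-1}$ times rational functions of $\omega$ over $\mathbb Q$. Laplace's formula thus gives
\[
\Phi_\alpha=\sum_rB_r\,U(\omega^{(r)},\hbar),\qquad U\in1+\hbar\,\mathbb Q(\zeta)(\omega)[[\hbar]].
\]
Here $B_r$ is $A_r(x^*)$ times a nonzero factor independent of $r$, and $B_r^{8c^2}$ is the value at $\omega^{(r)}$ of a fixed element of $\mathbb Q(\zeta)(\omega)$. No power of $\pi$ remains, since each integration contributes $(2\pi/\hbar)^{1/2}=(Y/(ic))^{1/2}$.

By \eqref{Eshift}, for $m\in\mathbb Z^I$ the quotient
\[
Q_m(q,\omega)=\F_0(\xi+m\sigma)/\F_0(\xi)
\]
is a rational function over $\mathbb Q$ which does not depend on $\gamma$. Its denominator is a product of monomials and of factors $1-q^l\omega_e$, $1-q^l\omega_e\omega_v^{\pm1}$ and $1-q\omega_v^2$. By \eqref{nondeg}, it is regular at $(\zeta,\omega^{(r)})$.

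The shift by $m\sigma$ preserves $\tw$, replaces $r$ by $r+am$, and moves $x$ by $O(1/Y)$. Since $x^*$ is a critical point, letting $Y\to\infty$ gives $B_{r+am}=B_rQ_m(\zeta,\omega^{(r)})$. For every $r$ we therefore have
\begin{equation}\label{Phi}
\Phi_\alpha=B_r\sum_{m\in\{0,\dots,c-1\}^I}Q_m(\zeta,\omega^{(r)})\,U(\zeta^m\omega^{(r)},\hbar).
\end{equation}
Thus there is a series $Z\in\mathbb Q(\zeta)(\omega)[[\hbar]]$ which takes the value $\Phi_\alpha^{8c^2}$ at every $c$-th root of $z$.

Now substitute $\rho(\xi_v)$ for $\xi_v$ in the integral $\Psi_0$, for any set of vertices. By \eqref{odd}, the only change in the integrand is that $\tw(\xi_v)$ becomes $-\tq^{-1}\tw(\xi_v)^{-1}$. The saddle point moves from $z_v$ to $z_v^{-1}$, and the exponential factor at the saddle point stays the same. The factor $\tw^{\pm1}$ affects only the linear part of the phase and a root of unity in the amplitude, so the computation above leads to the same series $Z$. Hence $Z$ also takes the value $\Phi_\alpha^{8c^2}$ at the $c$-th roots of every vector obtained from $z$ by inverting some of the $z_v$.

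By Proposition \ref{geometry}, the set of all these roots is stable under $\mathrm{Gal}(\overline{\mathbb Q}/F_K(\zeta))$. We conclude that $\Phi_\alpha^{8c^2}\in F_K(\zeta)[[\hbar]]$. If $\Phi_\alpha\ne0$, let $C_\alpha$ be its first nonzero coefficient. Then $C_\alpha^{8c^2}\in F_K(\zeta)$, and the binomial series shows that $\Phi_\alpha/C_\alpha\in F_K(\zeta)[[\hbar]]$. This proves (Z2).
\end{proof}

\subsection{Non-vanishing}

The idea is to conjugate $\zeta$ to $\ee(-1/c)$, and to recognize the constant term of \eqref{Phi} as another cell sum. The expectation that these constant terms obey a modularity law of their own is due to Garoufalidis and Zagier \cite{GZ}.

\begin{proof}[Proof of Theorem \ref{th3}]
If $c=1$, the sum \eqref{Phi} has a single term, and $\Phi_{\alpha,0}=B_0\ne0$. Applying (Z1) to $\gamma_0X=-1/X$ along the integers, we see that $\J_K(-1/N)\ne0$ for large $N$. The other values of $\J_K$ with denominator $N$ are its Galois conjugates. Hence $\J_K$ has finitely many zeros modulo $1$.

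Suppose that $\Phi_{\alpha,0}=0$. By \eqref{Phi}, we have $\sum_mQ_m(\zeta,\omega)=0$ for all $c$-th roots $\omega$ of $z$. Apply an automorphism of $\overline{\mathbb Q}$ which sends $\zeta$ to $\ee(-1/c)$, and let $z'$ be the image of $z$. Only finitely many $z'$ are possible, and all of them satisfy \eqref{nondeg}. Write $z_i'=\ee(-t_i)$ with $0\le\Re t_i<1$. Then
\begin{equation}\label{vanish}
\sum_{m\in\{0,\dots,c-1\}^I}Q_m\big(\ee(-1/c),(\ee(-t_i/c))_{i}\big)=0 .
\end{equation}

We now use the objects of Sections \ref{s2} and \ref{s3} for the fixed matrix $\gamma_0$, with $\kappa=0$ and with $Y=Y_0=N$ equal to the denominator $c$ of $\alpha$. In this case $\mathbb G=\mathbb C$, $\sigma=1$, $q=\ee(-1/c)$ and $\tq=1$. For large $c$, the points $t+m$ form a cell with $y_i=z_i'$, and with $C_0$ depending only on $K$. By \eqref{vanish}, the sum of $\F_0$ over this cell is zero.

On the other hand, Proposition \ref{cell} shows that this sum equals
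\[
\Psi_0(c)\prod_v\big(1/z_v'-z_v'\big)+O\big(c^Ce^{c\Vol(K)/(2\pi)-\eta c}\big).
\]
The product is $\gg1$ by \eqref{nondeg}. Since $\Phi_{0,0}\ne0$, we have $|\Psi_0(c)|\asymp c^{3/2-n}e^{c\Vol(K)/(2\pi)}$. This is a contradiction once $c$ is sufficiently large.
\end{proof}

\subsection{Growing denominators}

\begin{proof}[Proof of Corollary \ref{cor}]
Lemma \ref{statesum}, estimate \eqref{sudler} and the maximum principle on the disc $|\tq-\ee(X)|\le(2D)^{-4}$ give $|\J_K(X)|\ll\J_{4_1}(X)^C$.

By \cite[Theorem 3]{AB}, for all rationals $x\in(0,1)$ we have
\[
\log\frac{\J_{4_1}(x)}{\J_{4_1}(1/x)}=\frac{\Vol(4_1)}{2\pi x}+O(1+|\log x|).
\]
Iterating, we see that $\log\J_{4_1}(x)$ is at most a constant times the sum of the partial quotients of $x$. By a theorem of Yao and Knuth \cite{YK}, these sums add up to $O(D\log^2(2D))$ over all fractions in $(0,1)$ with denominator $D$.

The numbers $\J_K(X)$ under consideration are the conjugates of a nonzero algebraic integer, so their product has modulus at least $1$. It follows that the nonnegative quantities
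\[
Z(X)=C\log\J_{4_1}(X)+\max\big(0,-\log|\J_K(X)|\big)
\]
satisfy $\sum_XZ(X)\ll D\log^2(2D)$. By Theorem \ref{th2}, the claimed formula holds whenever $Z(X)\le\eta Y/2$.

If $D\le A/(\log A)^3$, this inequality holds for every $X$. In general it fails for $O(D\log^2(2D)/A)$ values of $X$, out of $\gg D/\log\log(3D)$. This is a proportion $o(1)$ when $D\le\exp(A^{0.49})$.
\end{proof}

\end{document}
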